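# Power-law fluctuations and the midpoint problem in first-passage percolation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study first-passage percolation on $\mathbb Z^d$, $d\ge2$, for a class of weight distributions that contains every distribution with a piecewise continuous density. We prove that the passage time between any two points at distance $n$ fluctuates on a scale of at least $n^{c/d}$, where $c>0$ is universal. For $d\ge3$, it was not known that the variance diverges. We also prove that geodesics with nearby endpoints coalesce. For weights with finite mean, we deduce a solution of the Benjamini–Kalai–Schramm midpoint problem in every dimension, with a power-law rate. No assumption on the limit shape is made. The main tool is a volume inequality for polytopes defined by upper bounds on sums over intervals.

## 1. Introduction

Give the edges of $\mathbb Z^d$, $d\ge2$, independent weights $t_e$ with law $G$ on $[0,\infty)$. The passage time $T(\pi)$ of a path is the sum of its weights, and $T(u,v)$ is the infimum of $T(\pi)$ over paths from $u$ to $v$. We assume throughout:

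**(A)** $G$ has a density $\rho$, and $G$-almost every point has a neighbourhood on which $\rho$ is essentially bounded below by a positive constant.

This holds whenever $\rho$ is continuous almost everywhere, for example for exponential, Gamma and uniform weights. It also holds when $\rho$ is supported on an interval and bounded below there, as in [DEP2].

Almost surely any two vertices are joined by a unique geodesic $\gamma(u,v)$. We write $|v|$ for the $\ell^1$ norm of a vertex. Unless stated otherwise, $C,c>0$ depend only on $d$ and $G$.

### Previous results

**Fluctuations.** For $d=2$, Newman–Piza [NP] and Pemantle–Peres [PP] proved that $\operatorname{Var}T(0,v)\ge c\log|v|$. Fluctuation bounds of order $\sqrt{\log|v|}$ were extended in [Ch, DHHX, BC], and Elboim [El] proved
$$\mathbb P\big(T(0,v)\in[y,y+1]\big)\le C/\sqrt{\log|v|}.$$
Newman and Piza also obtained the lower bound $1/8$ on a planar fluctuation exponent, in directions where the limit shape is curved. Such directions exist, but their argument does not identify one.

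For $d\ge3$, the best lower bound on the variance was a positive constant, due to Kesten [Ke2]. Whether the variance diverges is a long-standing question; see [ADH]. It has been debated whether there is an upper critical dimension above which the fluctuation exponent vanishes; see [Al2]. For the maximal deviation of the growing ball from its limit shape, Zhang [Zh] and Nakajima [Na] proved logarithmic lower bounds.

**The midpoint problem.** Benjamini, Kalai and Schramm [BKS] asked whether the probability that $\gamma(0,v)$ passes near $v/2$ tends to zero. For $d=2$ this was proved by Damron–Hanson [DH] under a differentiability assumption, and unconditionally by Ahlberg–Hoffman [AH]. Dembin, Elboim and Peled [DEP1] proved quantitative coalescence and a power-law rate in the plane, under a condition on the limit shape. A recent preprint [OA] rules out planar bigeodesics. All these arguments use planarity.

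For $d\ge3$, Alexander [Al1] solved the problem under unverified hypotheses. Unconditionally, Dembin, Elboim and Peled [DEP2] showed that at most $C(\epsilon)$ edges lie on $\gamma(0,v)$ with probability at least $\epsilon$. They left open whether these edges must be close to the endpoints.

### Results

Set
$$\beta=\frac{1}{10^{6}\,d}.$$

**Theorem 1 (fluctuations).** *Assume (A). For all $u\ne v$, $y\in\mathbb R$ and $h\ge1$,*
$$\mathbb P\big(|T(u,v)-y|\le h\big)\le C\,h\,|u-v|^{-\beta}.$$
*In particular, $\operatorname{Var}T(u,v)\ge c\,|u-v|^{2\beta}$ when $|u-v|$ is large.*

Thus the fluctuation exponent is positive in every dimension and every direction.

**Theorem 2 (coalescence).** *Assume (A). Fix $u,v$, an integer $m\ge1$ and $h\ge1$, and write $\gamma(u,v)=(\gamma_0,\dots,\gamma_N)$. With probability at least $1-Chm^{-\beta}$ the following holds. For all $u',v'$ with $T(u,u')+T(v,v')\le h$, the geodesic $\gamma(u',v')$ contains every $\gamma_i$ with $m\le i\le N-m$.*

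**Theorem 3 (midpoint problem).** *Assume (A) and $\mathbb Et_e<\infty$. For all $u,v$ and all $z\notin\{u,v\}$,*
$$\mathbb P\big(z\in\gamma(u,v)\big)\le C\min\big(|z-u|,|z-v|\big)^{-\beta/4}.$$

This proves the general form of the midpoint problem stated in [DEP2].

**Corollary 4 (shape fluctuations).** *Assume (A) and $\mathbb Et_e<\infty$. Let $\mu$ be a norm on $\mathbb R^d$, for instance the time constant. For $1\le h\le t/2$, the probability that*
$$\{x:\mu(x)\le t-h\}\subset\{x:T(0,x)\le t\}\subset\{x:\mu(x)\le t+h\}$$
*as subsets of $\mathbb Z^d$ is at most $C(ht^{-\beta})^{1/2}$, where $C$ may also depend on $\mu$.*

The exponent $\beta$ is far from the predicted one, which is $1/3$ for $d=2$, and we have not optimized it. Distributions with atoms, including the two-valued weights of [BKS], are not covered.

### Method

Condition on the geodesic and on all weights off it. The weights on the geodesic are then subject to one constraint for each subpath: the subpath must be no slower than its best detour. After a standard splitting of $G$, the remaining randomness is uniform on a polytope defined by upper bounds on interval sums.

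Section 2 proves a deterministic fact about such polytopes. If the total sum is too concentrated, then deleting the constraints that meet some block of bounded length multiplies the volume by a large power of the number of coordinates.

Section 3 shows that such a gain is atypical. Summed over all paths, the enlarged volumes count concatenations of geodesics that are broken in one small region, and $\mathbb Z^d$ has only polynomially many of these.

Apart from the Brunn–Minkowski inequality, the only outside result we use is the continuous Ahlswede–Daykin inequality ([AD]; see [KR, Theorem 2.1]). It states that for compact $E,E'\subset\mathbb R^n$,
$$|E|\,|E'|\le|E\wedge E'|\,|E\vee E'|.\tag{1}$$
Here $|\cdot|$ is volume, and $E\wedge E'$ and $E\vee E'$ consist of the coordinatewise minima and maxima of a point of $E$ and a point of $E'$.

## 2. A volume inequality

Let $V$ be a finite interval of integers, and write $x(I)=\sum_{i\in I}x_i$. A *system* on $V$ is a family $a=(a_I)$ of real numbers indexed by the nonempty subintervals of $V$. For a subinterval $J$ and $y\in\mathbb R$, define
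$$
\begin{aligned}
K(a)&=\{x\in[0,1]^V: x(I)\le a_I\text{ for all }I\},\\
K^J(a)&=\{x\in[0,1]^V: x(I)\le a_I\text{ for all }I\text{ disjoint from }J\},\\
F_a(y)&=\big|K(a)\cap\{x(V)\le y\}\big|.
\end{aligned}
$$

The function $F_a$ is nondecreasing, and it is $1$-Lipschitz by Fubini's theorem. By Brunn–Minkowski, $\log F_a$ is concave on $\{F_a>0\}$. Hence $F_a$ has a left derivative everywhere, which vanishes where $F_a$ does. **All derivatives below are left derivatives.**

**Theorem 5.** *Let $\lambda\ge1$, and let $B\ge10^5\lambda^2$ and $k\ge0$ be integers. Suppose $V$ is the union of $3^k$ consecutive blocks $J$ of $B$ integers each. For a system $a$ on $V$, put $S(a)=\sum_J|K^J(a)|$, where the sum is over these blocks. Then for every $y$,*
$$F_a'(y)^B\le e^{B-\lambda k}\,F_a(y)^{B-1}\,S(a).\tag{2}$$

We first prove a comparison lemma.

**Lemma 6.** *Let $a'$ be a system on $\{1,\dots,n\}$. Put $Q=K(a')$, $\Phi=F_{a'}$ and $A_i=x_i+\dots+x_n$. For $b\in\mathbb R^n$ let*
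$$H(b)=\big|Q\cap\{A_i\le b_i\text{ for all }i\}\big|.$$
*Write $\mathbf 1=(1,\dots,1)$ and $\mathbf e_1=(1,0,\dots,0)$. If $H(b)>0$ and $r\ge0$, then*
$$\frac{H(b-r\mathbf e_1)}{H(b)}\ge\frac{\Phi(b_1-r)}{\Phi(b_1)},\qquad\frac{H(b+r\mathbf 1)}{H(b)}\ge\frac{\Phi(b_1+r)}{\Phi(b_1)}.\tag{3}$$

*Proof.* Use $A=(A_1,\dots,A_n)$ as coordinates; this preserves volume. With $A_{n+1}=0$, all the inequalities defining $Q$, including $0\le x_i\le1$, have the form $A_i-A_j\le c_{ij}$. The solutions in $\mathbb R^{n+1}$ of such inequalities are closed under minima, maxima and adding constants. Therefore, for $A,A'\in Q$ and $r\ge0$,
$$(A+r\mathbf 1)\wedge A'\in Q,\qquad A\vee(A'-r\mathbf 1)\in Q,$$
since in both cases coordinate $n+1$ remains zero.

Let $E=Q\cap\{A\le b\}$. For the first inequality, apply (1) to $E$ and $Q\cap\{A_1\le b_1-r\}$. The minima lie in $Q\cap\{A\le b-r\mathbf e_1\}$, and the maxima lie in $Q\cap\{A_1\le b_1\}$.

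For the second, apply (1) to $E+r\mathbf 1$ and $Q\cap\{A_1\le b_1+r\}$. The minima lie in $Q\cap\{A\le b+r\mathbf 1\}$, and the maxima lie in $(Q\cap\{A_1\le b_1\})+r\mathbf 1$. ∎

### Proof of Theorem 5

We use induction on $k$.

**Base case.** For $k=0$ we have $S(a)=1$. We may assume $F_a(y)>0$, so that $y>0$. Scaling towards the origin gives $F_a(ry)\ge r^BF_a(y)$ for $0<r<1$. Hence $F_a'(y)\le BF_a(y)/y$. Also $F_a(y)\le y^B/B!$. Since $B^B/B!\le e^B$, inequality (2) follows.

**Setup for the inductive step.** Let $k\ge1$, assume the theorem for $k-1$, and put $\kappa=e^{B-\lambda(k-1)}$. Suppose that (2) fails for some $a$ and $y$.

Then $F_a'(y)>0$, so $y\le a_V$. Replacing $a_V$ by $y$ changes neither $S(a)$ nor $F_a$ on $(-\infty,y]$, so we assume $a_V=y$. Put
$$Z=|K(a)|>0,\qquad\theta=F_a'(a_V)/Z>0.$$
The failure of (2) says that
$$\kappa S(a)<e^\lambda Z\theta^B.\tag{4}$$

Let $\mathbf P$ be the uniform law on $K(a)$, with expectation $\mathbf E$. Let $D=a_V-x(V)\ge0$. Then $\theta=\lim_{h\downarrow0}h^{-1}\mathbf P(D<h)$. Set
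$$\varepsilon=\frac{2\lambda}{B}\le2\cdot10^{-5},\qquad\tau=\frac1{64\varepsilon}=\frac{B}{128\lambda},\qquad s=\frac\tau\theta.$$

Split $V$ into its left, middle and right thirds $L,M,R$. For $r\ge0$, let $a(r)$ be the system obtained by adding $r$ to $a_I$ for every $I\supset M$. Put $Z(r)=|K(a(r))|$.

We will derive incompatible bounds on $Z(s)$. The induction hypothesis in $L$ and $R$ will force nearly exponential growth of $Z(r)$ at rate $\theta$. The hypothesis in $M$ will allow only polynomial growth of degree $B$.

For $U\in\{L,M,R\}$, let $\Omega_U$ be the set of $w\in[0,1]^{V\setminus U}$ that satisfy the constraints indexed by intervals disjoint from $U$. For $w\in\Omega_U$, define a system on $U$ by
$$a^w_I=\min\{a_{I'}-w(I'\setminus U):I'\cap U=I\}.$$
The fibre of $K(a)$ over $w$ is $K(a^w)$. For a block $J\subset U$, the fibre of $K^J(a)$ over $w$ is $K^J(a^w)$. Hence
$$\int_{\Omega_U}S(a^w)\,dw=\sum_{J\subset U}|K^J(a)|\le S(a).\tag{5}$$

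**Step 1: the conditional density of $D$ at zero is nearly constant.**

Let $U\in\{L,R\}$ and $Z_w=|K(a^w)|$. Under $\mathbf P$, the vector $w=x_{V\setminus U}$ has density $Z_w/Z$ on $\Omega_U$. Given $w$, the sum $x(U)$ has density $F'_{a^w}/Z_w$. By the induction hypothesis, this density is everywhere at most
$$m_U:=\big(\kappa S(a^w)/Z_w\big)^{1/B}.$$
By (4) and (5),
$$\mathbf E\,m_U^B\le e^\lambda\theta^B.\tag{6}$$

Define
$$\theta_U=\lim_{h\downarrow0}h^{-1}\mathbf P(D<h\mid x_{V\setminus U})=\frac{F'_{a^w}\big(a_V-w(V\setminus U)\big)}{Z_w}.$$
The expressions in the limit are bounded by $m_U$. By dominated convergence, every event $\mathcal E$ determined by $x_{V\setminus U}$ satisfies
$$\mathbf E[\theta_U;\mathcal E]=\lim_{h\downarrow0}h^{-1}\mathbf P(D<h,\ \mathcal E).\tag{7}$$
In particular, $\mathbf E\theta_U=\theta$. By (6) and Jensen's inequality,
$$\mathbf E\max(\theta_U/\theta,1)\le(1+e^\lambda)^{1/B}\le e^{1.4\lambda/B}\le1+\varepsilon.$$
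Therefore
$$\mathbf E(\theta_U/\theta-1)_+=\mathbf E(1-\theta_U/\theta)_+\le\varepsilon.\tag{8}$$

**Step 2: the room available to the left third is spread out.**

Put
$$X=x(L),\qquad W=X+D=a_V-x(M)-x(R).$$
We claim that for every real measurable function $\zeta$ of $x_M$,
$$\mathbf P(\zeta-s<W\le\zeta)\le\tfrac13.\tag{9}$$

For $0<h<r$,
$$\{D<h,\ W>\zeta+r\}\subset\{D<h,\ X>\zeta\}.$$
The event $\{W>\zeta+r\}$ is determined by $x_{V\setminus L}$, and $\{X>\zeta\}$ is determined by $x_{V\setminus R}$. Apply (7) to each, and then let $r\downarrow0$. This gives
$$\mathbf E[\theta_L;W>\zeta]\le\mathbf E[\theta_R;X>\zeta].$$
By (8), it follows that $\mathbf P(W>\zeta)\le\mathbf P(X>\zeta)+2\varepsilon$. Since $X\le W$,
$$\mathbf P(X\le\zeta<W)\le2\varepsilon.$$

On $\{m_L\le2\theta\}$, the event $D\ge1/(4\theta)$ has conditional probability at least $1/2$ given $x_{V\setminus L}$. If it occurs and $\zeta<W\le\zeta+1/(4\theta)$, then $X\le\zeta<W$. Hence
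$$\mathbf P\Big(m_L\le2\theta,\ \ \zeta<W\le\zeta+\frac1{4\theta}\Big)\le4\varepsilon.$$
This also holds for every translate of $\zeta$.

The interval $(\zeta-s,\zeta]$ is covered by at most $4\tau+1$ intervals of length $1/(4\theta)$. By (6), $\mathbf P(m_L>2\theta)\le e^\lambda2^{-B}\le1/100$. So the probability in (9) is at most
$$4\varepsilon(4\tau+1)+\tfrac1{100}=\tfrac14+4\varepsilon+\tfrac1{100}<\tfrac13.$$

**Step 3: a lower bound on $Z(s)$.**

Write $L=\{1,\dots,n\}$, and fix $w=x_{V\setminus L}\in\Omega_L$ with $Z_w>0$. The intervals that meet $L$ are of two kinds.

- Those that do not contain $M$ lie in $L\cup M$. Their constraints say that $x_L\in Q=K(a')$, for a system $a'$ on $L$ that **depends only on $x_M$**.
- Those that contain $M$ meet $L$ in a final segment. Their constraints say that $A_i\le b_i$ for all $i\in L$, where $A_i=x_i+\dots+x_n$ and $b=b(w)$. The interval $V$ is of this kind, so $b_1\le W$.

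In the notation of Lemma 6, the fibre of $K(a(r))$ over $w$ has volume $H(b+r\mathbf 1)$ for $r\ge0$. In particular $Z_w=H(b)$, and
$$\frac{Z(s)}Z\ge\mathbf E\,\frac{H(b+s\mathbf 1)}{H(b)}.\tag{10}$$

Let $\eta=\Phi'/\Phi$, with $\eta=+\infty$ where $\Phi=0$. By log-concavity, $\eta$ is nonincreasing. Put
$$\theta_*=(1-4\varepsilon)\theta,\qquad\zeta=\sup\{y:\eta(y)\ge\theta_*\}\in[0,n].$$
Then $\zeta$ is a measurable function of $x_M$ alone.

By (8) and Markov's inequality, $\mathbf P(\theta_L\ge\theta_*)\ge3/4$. On this event $b_1=W$, since otherwise $D\ge W-b_1>0$ on the whole fibre and $\theta_L=0$. The first inequality in (3) then gives
$$\theta_*\le\theta_L=\lim_{h\downarrow0}\frac1h\Big(1-\frac{H(b-h\mathbf e_1)}{H(b)}\Big)\le\eta(W).$$
Thus $W\le\zeta$ on this event.

By (9), the event $\{\theta_L\ge\theta_*,\ W\le\zeta-s\}$ therefore has probability at least $3/4-1/3>1/3$. On it, $\eta\ge\theta_*$ throughout $[W,W+s)$. The second inequality in (3) gives
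$$\frac{H(b+s\mathbf 1)}{H(b)}\ge\frac{\Phi(W+s)}{\Phi(W)}\ge e^{\theta_*s}.$$
Inserting this in (10), we obtain
$$\log\frac{Z(s)}Z\ge(1-4\varepsilon)\tau-\log3.\tag{11}$$

**Step 4: an upper bound on $Z(s)$.**

For $w\in\Omega_M$, the systems $a(r)^w$ and $a^w$ differ only in the entry indexed by $M$. Hence $S(a(r)^w)=S(a^w)$. With $F_w=F_{a(s)^w}$, we have
$$Z(r)=\int_{\Omega_M}F_w(a^w_M+r)\,dw,\qquad0\le r\le s.$$
The integrands are $1$-Lipschitz in $r$, so $Z(r)$ is Lipschitz and we may differentiate under the integral. The induction hypothesis, Hölder's inequality, (5) and (4) give, for $0<r\le s$,
$$
\begin{aligned}
Z'(r)&\le\int_{\Omega_M}F_w(a^w_M+r)^{1-1/B}\big(\kappa S(a^w)\big)^{1/B}\,dw\\
&\le Z(r)^{1-1/B}\big(\kappa S(a)\big)^{1/B}\\
&\le(1+\varepsilon)\,\theta\,Z^{1/B}Z(r)^{1-1/B}.
\end{aligned}
$$
Integrating yields $(Z(s)/Z)^{1/B}\le1+(1+\varepsilon)\tau/B$. Since $\log(1+z)\le z-z^2/4$ on $[0,1]$,
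$$\log\frac{Z(s)}Z\le(1+\varepsilon)\tau-\frac{\tau^2}{4B}.\tag{12}$$

**Conclusion.** Together, (11) and (12) imply
$$\frac{B}{65536\,\lambda^2}=\frac{\tau^2}{4B}\le5\varepsilon\tau+\log3=\frac5{64}+\log3<1.2.$$
The left side exceeds $1.5$, because $B\ge10^5\lambda^2$. This contradiction proves Theorem 5. ∎

## 3. Conditioning on the geodesic

### A uniform component of the weights

Let $\delta=(4de)^{-2}$. By (A) and inner regularity, there are $\alpha>0$ and $\omega\in(0,1]$ with the following property. Some finite union $\Sigma$ of intervals $[j\omega,(j+1)\omega)$, with integers $j\ge1$, satisfies $G(\Sigma)>1-\delta$ and $\rho\ge\alpha$ almost everywhere on $\Sigma$. Rescaling the weights changes only the constants in our results, so we assume $\omega=1$.

Given the weights, independently declare each edge *active* with probability $q(t_e)$, where $q=\alpha/\rho$ on $\Sigma$ and $q=0$ elsewhere. Then
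$$\mathbb P(e\text{ is active},\ t_e\in dt)=\alpha\,1_\Sigma(t)\,dt.$$
Let $\mathcal H$ be the $\sigma$-field generated by the set of active edges, the integer parts of the active weights, and the inactive weights. Given $\mathcal H$, the fractional parts of the active weights are independent and uniform on $[0,1]$.

Choose $q_0>0$ such that $\mathbb P(q(t_e)\ge q_0)\ge1-\delta$. Call $e$ *regular* if $q(t_e)\ge q_0$. A regular edge has weight at least $1$. The next lemma is a standard path-counting estimate; compare [Ke1].

**Lemma 7.** *Fix a vertex $z$ and an integer $m\ge1$.*

*(a) With probability at least $1-e^{-m}$, every self-avoiding path of $m$ edges from $z$ has at least $m/2$ regular edges, and hence passage time at least $m/2$.*

*(b) With probability at least $1-Ce^{-cm}$, every geodesic of $m$ edges from $z$ contains an active edge.*

*Proof.* The failure probability in (a) is at most $(2d)^m2^m\delta^{m/2}=e^{-m}$. By Borel–Cantelli, this also shows that geodesics exist. They are unique because $G$ has no atoms.

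For (b), condition on weights for which the event in (a) holds. There are at most $(2m+1)^d$ geodesics of $m$ edges from $z$, since each is determined by its other endpoint. Each has no active edge with conditional probability at most $(1-q_0)^{m/2}$. ∎

### The main estimate

**Proposition 8.** *Let $u,v,z\in\mathbb Z^d$, let $\ell\ge1$ be an integer, and let $\Pi$ be a deterministic set of self-avoiding paths from $u$ to $v$. Suppose that for each $\pi\in\Pi$ we are given:*

- *a deterministic subpath $\sigma(\pi)$ with $\ell$ edges, lying within distance $2\ell$ of $z$;*
- *a random variable $Y_\pi\in\mathbb R\cup\{\infty\}$ determined by the weights off $\sigma(\pi)$.*

*Then, with $\gamma=\gamma(u,v)$, for every $h\ge1$,*
$$\mathbb P\big(\gamma\in\Pi,\ |T(u,v)-Y_\gamma|\le h\big)\le Ch\ell^{-\beta}.$$

*Proof.* We may assume that $\ell$ is large. Put
$$\lambda=2d\log3,\qquad B=5\cdot10^5d^2,\qquad g=\lceil(\log\ell)^2\rceil.$$
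Then $B\ge10^5\lambda^2$ and $d/B=2\beta$. Let $k$ be the largest integer with $B3^kg\le\ell$. Put $n=B3^k$ and $V=\{1,\dots,n\}$. By the choice of $k$,
$$e^{-\lambda k}=3^{-2dk}\le(3Bg/\ell)^{2d}.\tag{13}$$

Call $\pi\in\Pi$ *admissible* if every $g$ consecutive edges of $\sigma(\pi)$ include an active edge. This property is $\mathcal H$-measurable. By Lemma 7(b),
$$\mathbb P(\gamma\in\Pi,\ \gamma\text{ is not admissible})\le C\ell^de^{-cg}\le C\ell^{-1}.\tag{14}$$

**Step 1: the polytope of a path.**

Let $\pi=(\pi_0,\dots,\pi_N)$ be admissible. Let $e_1,\dots,e_n$ be the first $n$ active edges of $\sigma(\pi)$, in order. Let $x=x^\pi\in[0,1]^V$ be the vector of fractional parts of their weights.

Let $\mathcal F_\pi$ be generated by $\mathcal H$ and the fractional parts of all other active weights. Given $\mathcal F_\pi$, the vector $x$ is uniform on $[0,1]^V$ and $Y_\pi$ is fixed. Write $T^0$ for passage times with $x$ replaced by $0$.

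For $i<j$, let $\Delta_{ij}$ be the infimum of the passage times of paths from $\pi_i$ to $\pi_j$ that use no edge of $\pi$, with $\inf\emptyset=\infty$. Then $\pi$ is a geodesic if and only if
$$T(\pi[i,j])\le\Delta_{ij}\qquad\text{for all }i<j.\tag{15}$$
Necessity is clear. For sufficiency, split any path from $u$ to $v$ at its visits to vertices of $\pi$. Each piece is an edge of $\pi$ or uses no edge of $\pi$. By (15), a piece from $\pi_i$ to $\pi_j$ costs at least $|T(\pi[0,j])-T(\pi[0,i])|$. These bounds sum to at least $T(\pi)$.

Put
$$I_{ij}=\{p\in V:e_p\in\pi[i,j]\},\qquad c_{ij}=\Delta_{ij}-T^0(\pi[i,j]).$$
Each $I_{ij}$ is an interval, possibly empty, and (15) reads $x(I_{ij})\le c_{ij}$.

Let $\mathcal A_\pi\in\mathcal F_\pi$ be the event that $\pi$ is admissible and all $c_{ij}\ge0$. It holds whenever $\pi$ is admissible and a geodesic. On $\mathcal A_\pi$, define an $\mathcal F_\pi$-measurable system by
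$$a^\pi_I=\min\big(\{n\}\cup\{c_{ij}:I_{ij}\supset I\}\big).$$
Since the coordinates of $x$ are nonnegative, on $\mathcal A_\pi$ we have, for every $x\in[0,1]^V$,
$$\pi\text{ is a geodesic}\iff x\in K(a^\pi).\tag{16}$$
The definition also gives
$$a^\pi_I\le a^\pi_{I'}\qquad\text{whenever }I\subset I'.\tag{17}$$

By (16) and uniqueness of the geodesic,
$$\sum_{\pi\in\Pi}\mathbb E\big[\,|K(a^\pi)|\,;\mathcal A_\pi\big]\le1.\tag{18}$$

**Step 2: the enlarged polytopes.** We claim that
$$\sum_{\pi\in\Pi}\mathbb E\big[S(a^\pi);\mathcal A_\pi\big]\le C\ell^dg^{dB}.\tag{19}$$
The left side is the expected number of pairs $(\pi,J)$, with $J$ one of the $3^k$ blocks, such that $\mathcal A_\pi$ holds and $x^\pi\in K^J(a^\pi)$.

Take such a pair. Deleting the $B$ edges $e_p$, $p\in J$, cuts $\pi$ into $B+1$ subpaths, some of which may be single vertices. We show that each is a geodesic in the actual environment.

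Let $\pi'$ be one of them, and let $I'=\{p:e_p\in\pi'\}$. This is an interval, possibly empty, that is disjoint from $J$. Let $x'$ equal $x^\pi$ on $I'$ and $0$ elsewhere. If an interval $I$ meets $I'$, then $x^\pi\in K^J(a^\pi)$ and (17) give
$$x'(I)=x^\pi(I\cap I')\le a^\pi_{I\cap I'}\le a^\pi_I.$$
Otherwise $x'(I)=0\le a^\pi_I$. Thus $x'\in K(a^\pi)$.

By (16), $\pi$ is a geodesic when $x^\pi$ is replaced by $x'$, and hence so is $\pi'$. Returning from $x'$ to $x^\pi$ only raises weights off $\pi'$. So $\pi'$ is a geodesic in the actual environment.

Almost surely all geodesics in the actual environment are unique. The pair $(\pi,J)$ is therefore determined by the ordered list of the $B$ deleted edges, each oriented along $\pi$. The first of these starts within distance $2\ell$ of $z$. Each later one starts within distance $g$ of the start of the previous one, by admissibility. There are at most $C\ell^dg^{dB}$ such lists, which proves (19).

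**Step 3: summing over paths.**

We have $T(\pi)=T^0(\pi)+x(V)$. By (16) and Theorem 5, on $\mathcal A_\pi$,
$$
\begin{aligned}
\mathbb P\big(\gamma=\pi,\ |T(\pi)-Y_\pi|\le h\mid\mathcal F_\pi\big)&\le2h\sup_yF'_{a^\pi}(y)\\
&\le2h\,e^{1-\lambda k/B}\,|K(a^\pi)|^{1-1/B}S(a^\pi)^{1/B}.
\end{aligned}
$$
Take expectations over $\mathcal A_\pi$ and sum over $\pi$. Apply Hölder's inequality jointly to the sum and the expectation. By (13), (18) and (19), the total is at most
$$2eh\,\big(e^{-\lambda k}\,C\ell^dg^{dB}\big)^{1/B}\le Ch\,g^{d+1}\ell^{-d/B}\le Ch\ell^{-\beta}.$$
Adding (14) completes the proof. ∎

## 4. Proofs of the main results

**Proof of Theorem 1.** Apply Proposition 8 with $z=u$ and $\ell=|u-v|$. Let $\Pi$ be the set of all self-avoiding paths from $u$ to $v$, let $\sigma(\pi)$ consist of the first $\ell$ edges of $\pi$, and let $Y_\pi=y$. This gives the first assertion.

For large $\ell$, take $h=\ell^\beta/(2C)$. Then $\mathbb E(T(u,v)-y)^2\ge h^2/2$ for every $y$, which gives the variance bound. ∎

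**Proof of Theorem 2.** We may assume that $m$ is large and $h\le m^\beta$. Put $\ell=\lfloor m/2\rfloor$, so that $h<\ell/2$. Let $\Pi$ be the set of self-avoiding paths from $u$ to $v$ with at least $4\ell$ edges. If $\gamma=\gamma(u,v)$ is not in $\Pi$, the conclusion is vacuous.

For $\pi\in\Pi$ with $N$ edges, put
$$\sigma_1(\pi)=\pi[\ell,2\ell],\qquad\sigma_2(\pi)=\pi[N-2\ell,N-\ell].$$
Let $Y^i_\pi\ge T(u,v)$ be the infimum of the passage times of paths from $u$ to $v$ that use no edge of $\sigma_i(\pi)$.

Apply Proposition 8 to $\sigma_1$ with $z=u$, and to $\sigma_2$ with $z=v$. Apply Lemma 7(a) at $u$ and at $v$. Outside an event of probability $Chm^{-\beta}$, if $\gamma\in\Pi$ then both of the following hold:

1. Every path from $u$ to $v$ with passage time at most $T(u,v)+2h$ uses an edge of $\sigma_1(\gamma)$ and an edge of $\sigma_2(\gamma)$.
2. Every vertex of $\sigma_1(\gamma)\cup\sigma_2(\gamma)$ is at $T$-distance at least $\ell/2>h$ from both $u$ and $v$.

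Suppose $T(u,u')+T(v,v')\le h$. By the triangle inequality, the concatenation of $\gamma(u,u')$, $\gamma(u',v')$ and $\gamma(v',v)$ has passage time at most $T(u,v)+2h$. By property 1, it meets both $\sigma_1(\gamma)$ and $\sigma_2(\gamma)$. By property 2, its first and last pieces meet neither.

Hence $\gamma(u',v')$ contains vertices $\gamma_i$ and $\gamma_j$ with $i\le m$ and $j\ge N-m$. By uniqueness of geodesics, it contains $\gamma[i,j]$. ∎

**Proof of Theorem 3.** We pass from coalescence to the midpoint bound by averaging over translations, as in [DEP1]. Put
$$m=\min(|z-u|,|z-v|),\qquad r=m^{\beta/2},\qquad h=r^{3/2},\qquad\Lambda=\{y\in\mathbb Z^d:|y|\le r\}.$$
For $y\in\Lambda$ we have $\mathbb ET(0,y)\le r\,\mathbb Et_e$, so
$$\mathbb P\big(T(0,y)>h/2\big)\le Cr^{-1/2}.\tag{20}$$

If $z\in\gamma(u,v)$, then $z$ is at least $m$ steps from both ends. Also $hm^{-\beta}=r^{-1/2}$. So Theorem 2 and (20) give, for each $y\in\Lambda$,
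$$\mathbb P\big(z\in\gamma(u,v)\big)\le\mathbb P\big(z\in\gamma(u-y,v-y)\big)+Cr^{-1/2}.$$
The probability on the right equals $\mathbb P(z+y\in\gamma(u,v))$. Averaging over $y$ gives
$$\mathbb P\big(z\in\gamma(u,v)\big)\le\frac{\mathbb E\,\#\big(\gamma(u,v)\cap(z+\Lambda)\big)}{\#\Lambda}+Cr^{-1/2}.\tag{21}$$

Call $w\in z+\Lambda$ *near* if $T(z,w)\le h/2$. By (20), the expected fraction of vertices of $z+\Lambda$ that are not near is at most $Cr^{-1/2}$.

Let $p=\lceil3h\rceil$, and suppose $\gamma(u,v)$ contains more than $p$ near vertices. Its segment from the first to the last of them starts in $z+\Lambda$, has at least $p$ edges, and has passage time at most $h<p/2$. By Lemma 7(a), this has probability at most $\#\Lambda\cdot e^{-p}$.

The right side of (21) is therefore at most
$$Cr^{-1/2}+\frac p{\#\Lambda}+\#\Lambda\cdot e^{-p}.$$
Since $cr^d\le\#\Lambda\le Cr^d$ and $d\ge2$, this is at most $Cr^{-1/2}=Cm^{-\beta/4}$. ∎

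**Proof of Corollary 4.** We may assume that $t$ is large. On the positive first coordinate axis, let $x$ be the last lattice point with $\mu(x)\le t-h$, and let $x'$ be the first with $\mu(x')>t+h$. Then $|x|\ge ct$ and $\mathbb ET(x,x')\le Ch$.

The two inclusions imply $T(0,x)\le t<T(0,x')$, and hence $|T(0,x)-t|\le T(x,x')$. By Markov's inequality and Theorem 1, this has probability at most $Ch/h'+Ch't^{-\beta}$ for every $h'\ge1$. Take $h'=(ht^\beta)^{1/2}$. ∎
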